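\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Q{\mathbb{Q}}
\newcommand\bE{\mathbb{E}}
\newcommand\bF{\mathbb{F}}
\newcommand\M{\mathcal{M}}
\newcommand\calC{\mathcal{C}}
\newcommand\calS{\mathcal{S}}
\newcommand\calF{\mathcal{F}}
\newcommand\calZ{\mathcal{Z}}
\newcommand\calK{\mathcal{K}}
\newcommand\calJ{\mathcal{J}}
\newcommand\calI{\mathcal{I}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Pf{\operatorname{Pf}}
\newcommand\FZ{\operatorname{FZ}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Fab{\mathrm{Fab}}

\title[Faber's relations and the Faber--Zagier relations]{Faber's relations generate the Faber--Zagier ideal\\ of the moduli space of curves}
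\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faber's method produces relations among the kappa classes on the moduli space $\M_g$ of smooth curves from the vanishing of Chern classes on a power of the universal curve.
The Faber--Zagier relations form a second family, given by a hypergeometric formula.
We prove that the two families generate the same ideal for every $g\ge 2$.
We also show that they agree on the $n$-th power of the universal curve if and only if $n\le 2g+1$, and that a single one of Faber's Chern classes generates all of his relations.
\end{abstract}
\maketitle

\section{Introduction}

The tautological ring $R^*(\M_g)$ of the moduli space of smooth curves of genus $g\ge 2$ is the subring of the rational Chow ring generated by $\kappa_1,\kappa_2,\dots$.
To describe it is to describe an ideal of $\Q[\kappa_1,\kappa_2,\dots]$.
Two families of elements of this ideal have shaped the subject.

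The first is due to Faber \cite{Faber}.
Let $\calC_g^n$ be the $n$-th fibre power of the universal curve, $\bE$ the Hodge bundle, and $\bF_n$ the bundle on $\calC_g^n$ with fibre $H^0(K_C|_{x_1+\dots+x_n})$.
The evaluation map $\bE\to\bF_{2g-1}$ is injective on every fibre, so that
\begin{gather*}
 c_j(\bF_{2g-1}-\bE)=0\qquad (j\ge g).
\end{gather*}
Multiply this class by a monomial in the cotangent classes and the diagonals, push it forward to $\M_g$, and express the Chern classes of $\bE$ by Mumford's formula.
The result is a polynomial in the kappa classes.
We write $I_g^{\Fab}$ for the ideal generated by all such polynomials.
Faber used them to compute $R^*(\M_g)$ in low genus, and these computations were the basis of his Gorenstein conjecture.

The second family was conjectured by Faber and Zagier and proved by Pandharipande--Pixton \cite{PP} using stable quotients.
Pandharipande--Pixton--Zvonkine \cite{PPZ} gave another proof in cohomology using $3$-spin curves.
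We write $I_g^{\FZ}$ for the ideal it generates (see Section \ref{secfamilies}).
Pixton \cite{Pixton} has recently disproved the Gorenstein conjecture in genus $25$, while the conjecture that $I_g^{\FZ}$ contains every relation on $\M_g$ remains open.

The two ideals have been compared by computer in low genus.
Whether Faber's relations generate the Faber--Zagier relations in general is recorded as an open problem in Larson's survey \cite[Section 4]{Larson}, and we know of no earlier proof of the opposite inclusion either.
We prove both inclusions.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
For every $g\ge 2$, we have $I_g^{\Fab}=I_g^{\FZ}$.
\end{theorem}

Both constructions also give relations on $\calC_g^n$.
They form ideals $\calF_n$ and $\calZ_n$ in a formal model of the tautological ring of $\calC_g^n$, and we determine exactly when these agree.

\begin{theorem}[Theorems \ref{main} and \ref{sharp}, Corollary \ref{single}]
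For $g\ge2$ and $n\ge0$, we have $\calF_n\subset\calZ_n$, with equality if and only if $n\le 2g+1$.
All the ideals $\calF_n$ are generated, under products, pull-backs and push-forwards, by the single class $c_g(\bF_{2g-1}-\bE)$.
\end{theorem}

Our method is adapted from Katada's determination of the algebra generated by the Johnson class of the IA-automorphism group of a free group \cite{Katada}, which builds on Lindell \cite{Lindell}.
There, one tensors with powers of the standard representation, turns the invariants into graphs modulo the IH-relation, and traps the answer between two bounds that coincide.
That argument works in a stable range.
We apply it to the symplectic group outside the stable range, where invariant theory imposes a Pfaffian relation $\Pf$.
Let $Y$ be the Gross--Schoen class, which plays the role of the Johnson class.
Our lower bound for Faber's relations is the system generated by the product $Y\cdot\Pf$, and our upper bound is the system generated by $\Pf$.
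The two bounds meet on $\M_g$ because every graph of positive weight is built from $Y$.

Several ingredients come from earlier work.
The contraction formulas are those of Kawazumi--Morita \cite{KM}, and we use the projectors of Petersen--Tavakol--Yin \cite{PTY}.
Morita \cite{Morita} and Randal-Williams \cite{RW} obtained tautological relations from symplectic invariant theory; the latter remarks that Faber's method seems unrelated to this one.
Passing from a tensor category to an equivariant algebra, as in Lemma \ref{universal}, is a construction of O'Sullivan \cite{OSullivan}; see also \cite{KRW}.
The link between the Faber--Zagier series and the Airy function is explained in \cite{BJP}, and viewing the relations as cancellation of poles follows \cite{PPZ,Janda}.

We do not prove that $I_g^{\FZ}$ contains all relations.
Theorem \ref{intromain} shows that Faber's method cannot produce a counterexample in any genus.

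\section{The comparison of the two ideals}

Throughout, $g\ge2$ is fixed.

\subsection{Formal tautological rings}

Let $\calS_0=\Q[\kappa_1,\kappa_2,\dots]$, and put $\kappa_0=2g-2$ and $\kappa_{-1}=0$.
Let $\calS_n$ be the commutative $\calS_0$-algebra generated by $\psi_i$ and $\Delta_{ij}=\Delta_{ji}$, for distinct $i,j\in[n]$, subject to
\begin{gather*}
 \Delta_{ij}\Delta_{jk}=\Delta_{ij}\Delta_{ik},\qquad \Delta_{ij}\psi_i=\Delta_{ij}\psi_j,\qquad \Delta_{ij}^2=-\psi_i\Delta_{ij}.
\end{gather*}
It is graded by codimension.
We allow any finite set of points in place of $[n]$.

For a nonempty set $B$ of points, let $\Delta_B$ be the product of the $\Delta_{ij}$ over the edges of a tree on $B$.
For a function $f$ of $\psi$, write $f_i=f(\psi_i)$ and $\Delta_Bf_B=\Delta_Bf_i$ with $i\in B$.
The monomials $\prod_{B\in P}\Delta_B\psi_B^{k_B}$, where $P$ runs over the partitions of $[n]$, form an $\calS_0$-basis of $\calS_n$.
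The push-forward $\int_y$ forgetting the point $y$ is linear over the classes not involving $y$, and is given by $\int_y\Delta_{iy}=1$ and $\int_y\psi_y^{k+1}=\kappa_k$.
These are the rules of \cite{Faber}.
We write $\int$ for the push-forward to $\calS_0$.
Induction on $n$ gives
\begin{gather}\label{cycle}
 \prod_{i=1}^n\Bigl(f_i-\sum_{j<i}\Delta_{ij}\Bigr)=\sum_{P}\prod_{B\in P}(-1)^{|B|-1}(|B|-1)!\,\Delta_Bf_B .
\end{gather}

A \emph{system} is a family of homogeneous ideals $\calI_n\subset\calS_n$ that is stable under relabelling, pull-back and push-forward.
The $n$-th term of the system generated by homogeneous classes $x\in\calS_m$ is spanned by the push-forwards to $\calS_n$ of the products $xM$, where $x$ is placed on $m$ new points and $M\in\calS_{m+n}$.

\subsection{The two families of relations}\label{secfamilies}

With $B_{2k}$ the Bernoulli numbers, put
\begin{gather*}
 c(\bE)=\sum_i\lambda_i=\exp\sum_{k\ge1}\frac{B_{2k}\,\kappa_{2k-1}}{2k(2k-1)},\qquad
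 c(\bF_n)=\prod_{i=1}^n\Bigl(1+\psi_i-\sum_{j<i}\Delta_{ij}\Bigr),
\end{gather*}
and $c(\bF_n-\bE)=c(\bF_n)/c(\bE)$.
Let $\calF$ be the system generated by the classes $c_j(\bF_{2g-1}-\bE)$ with $j\ge g$.
By definition, $\calF_0=I_g^{\Fab}$.

We recall the Faber--Zagier relations from \cite{PP}.
Let
\begin{gather*}
 A(t)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}t^k,\qquad
 B(t)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}\frac{6k+1}{6k-1}t^k,\\
 \Psi(t,p)=\Bigl(1+\sum_{i\ge1}p_{3i}t^i\Bigr)A(t)+\Bigl(\sum_{i\ge0}p_{3i+1}t^i\Bigr)B(t).
\end{gather*}
Let $\gamma$ be obtained from $\log\Psi$ by replacing $t^r$ with $\kappa_rt^r$.
For a partition $\sigma$ with no part congruent to $2$ modulo $3$, let $\FZ(r,\sigma)$ be the coefficient of $t^rp^\sigma$ in $\exp(-\gamma)$.
The ideal $I_g^{\FZ}$ is generated by those $\FZ(r,\sigma)$ for which $g-1+|\sigma|-3r$ is negative and even.

To define the pointed version, let $s=a^2$.
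The Airy equation $\hbar^2\partial_s^2y=sy$ has the formal solution $y=\exp(W/\hbar)$, where
\begin{gather*}
 W(s,\hbar)=\frac23a^3-\frac{\hbar}{2}\log a+\hbar\log A\Bigl(\frac{\hbar}{576a^3}\Bigr).
\end{gather*}
The classical expansion of $\partial_sy$ shows that $u=\partial_sW$ equals $-aB/A$, evaluated at $\hbar/576a^3$.
We have $u=a+O(\hbar)$ and
\begin{gather}\label{riccati}
 u^2+\hbar\,\partial_su=s .
\end{gather}
From now on we substitute $\hbar=-\psi$.
Define
\begin{gather*}
 G_0=a^{g-1}\exp\int\hbar\log A\Bigl(\frac{\hbar}{576a^3}\Bigr),\\
 G_n=G_0\sum_P\prod_{B\in P}\Delta_B\,(\partial_s^{|B|-1}u)_B=\sum_{r\ge0}R_n^r\,a^{g-1+n-3r},
\end{gather*}
where $R_n^r\in\calS_n$ has codimension $r$.
Let $\calZ$ be the system generated by those $R^r_n$ for which $g-1+n-3r$ is negative and even.
Up to normalization, these are the Faber--Zagier relations on $\calC_g^n$ considered in \cite{PTY}.

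\begin{lemma}\label{unpointed}
We have $\calZ_0=I_g^{\FZ}$.
\end{lemma}

\begin{proof}
The ideal $\calZ_0$ is spanned by the coefficients of negative even powers of $a$ in the series $\int MG_n$, with $M\in\calS_n$.

Let $\nu_n=\prod_i(\hbar_i-\sum_{j<i}\Delta_{ij})$.
This class is symmetric by \eqref{cycle}.
It is annihilated by $\Delta_{12}$, hence by every diagonal.
Formula \eqref{cycle} also gives
\begin{gather*}
 \exp\int\hbar\log(1+f)=\sum_{n\ge0}\frac1{n!}\int\nu_nf_1\cdots f_n .
\end{gather*}
After the substitution $t=-1/576a^3$ and $p_c=a^cq_c$, the series $a^{g-1}\exp(-\gamma)$ becomes $G_0\exp\int\hbar\log(1+f)$ with
\begin{gather*}
 f=\sum_{i\ge1}q_{3i}(\hbar/576)^i-u\sum_{i\ge0}q_{3i+1}(\hbar/576)^i .
\end{gather*}
Let $\sigma$ have parts $\sigma_1,\dots,\sigma_n$, ordered so that the first $n'$ are those congruent to $1$ modulo $3$.
Since $\nu_nG_{n'}=\nu_nG_0u_1\cdots u_{n'}$, the coefficient of $q^\sigma$ gives
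\begin{gather}\label{FZformula}
 \int\nu_n\prod_{i=1}^n\hbar_i^{\lfloor\sigma_i/3\rfloor}\,G_{n'}
 =C_\sigma\sum_r(-576)^{-r}\FZ(r,\sigma)\,a^{g-1+|\sigma|-3r}
\end{gather}
for a rational number $C_\sigma\neq0$.
Hence $I_g^{\FZ}\subset\calZ_0$.

For the converse we use the identities
\begin{gather}
 \int_{n+1}G_{n+1}=\partial_sG_n,\label{string}\\
 \Delta_{n+1,n+2}\,G_{n+2}=\Delta_{n+1,n+2}\Bigl(sG_n+\sum_{i=1}^n\Delta_{i,n+1}G_{[n]\setminus\{i\}}\Bigr).\label{SD}
\end{gather}
For \eqref{string}, note that the last point either forms a block, contributing $\int u=\partial_s\log G_0$, or joins another block, whose factor it differentiates.
For \eqref{SD}, group the terms by the union of the blocks containing $n+1$ and $n+2$.
If this union has $j$ further points, its contribution is $\partial_s^j(u^2+\hbar\partial_su)$, which equals $\partial_s^js$ by \eqref{riccati}.

Let $N$ be the space of series whose coefficients of negative even powers of $a$ lie in $I_g^{\FZ}$.
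It is stable under $\partial_s$ and under multiplication by $\calS_0[s]$.
We show by induction on $n$ that $\int MG_n\in N$ for every basis monomial $M$.
If $M$ contains a diagonal, this follows from \eqref{SD}.
If $M$ does not involve one of the points, it follows from \eqref{string}.
Otherwise $M=\pm\prod_i\hbar_i^{k_i+1}$ with $k_i\ge0$.
Modulo diagonals this equals $\pm\nu_n\prod_i\hbar_i^{k_i}$, and we apply \eqref{FZformula} with $\sigma_i=3k_i+1$.
The last case includes $n=0$.
\end{proof}

\subsection{Graph calculus}

Put $k=\kappa_1/(4g-4)$ and define $o\in\calS_1$ by $\psi=(2g-2)o+k$.
Then $\int o=1$ and $\int o^2=0$.
Put $\pi_{ij}=\Delta_{ij}-o_i-o_j$.
As correspondences, $o_1$, $\pi_{12}$ and $o_2$ are orthogonal idempotents with sum $\Delta_{12}$.

Let $\Pi$ be the projector on $\calS_n$ obtained by applying $\pi$ at every point, and let $T_n$ be its image.
Every system is stable under $\Pi$, and $\Pi$ is self-adjoint for the push-forward pairing.
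We have
\begin{gather}\label{kunneth}
 \calS_n=\bigoplus_{[n]=S_0\sqcup S_1\sqcup S_2}T_{S_1}\cdot\prod_{i\in S_2}o_i ,
\end{gather}
and every system decomposes accordingly.
The \emph{weight} of an element of $T_n$ of codimension $d$ is $2d-n$.

For $i\ge0$ and a finite set $S$, define
\begin{gather*}
 m_i(S)=\int_yo_y^i\prod_{j\in S}\pi_{yj}\in T_S .
\end{gather*}
This class has weight $2i+|S|-2$, and we think of it as a vertex with legs $S$.
By the description of the basis of $\calS_n$, products of such classes span $T_n$ over $\calS_0$.
We have
\begin{gather*}
 m_0(\emptyset)=m_2(\emptyset)=m_0(1)=m_1(1)=0,\qquad m_1(\emptyset)=1,\qquad m_0(1,2)=\pi_{12}.
\end{gather*}
So all weights are nonnegative.
The weight $0$ part of $T_n$ is spanned by the \emph{matchings}, that is, the products of classes $\pi_{ij}$ on disjoint pairs.
The weight $1$ part is spanned by the products of a matching with one copy of
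\begin{gather*}
 Y=m_0(1,2,3).
\end{gather*}

The contraction $c_{bc}(x)=\int_b\int_c\Delta_{bc}\,x$ joins two legs and preserves the weight.
It takes $\pi_{yb}\pi_{y'c}$ to $\pi_{yy'}=\Delta_{yy'}-o_y-o_{y'}$, whose restriction to the diagonal is $-2g\,o-k$.
Hence
\begin{align}
 c_{bc}\bigl(m_i(S,b)\,m_j(S',c)\bigr)&=m_{i+j}(S,S')-m_{i+1}(S)m_j(S')-m_i(S)m_{j+1}(S'),\label{edge}\\
 c_{bc}\,m_i(S,b,c)&=-2g\,m_{i+1}(S)-k\,m_i(S).\label{loop}
\end{align}
The IH-relation is the statement that the first term on the right of \eqref{edge} is symmetric in all its legs.
In particular $c_{12}\pi_{12}=-2g$.

Let $\calS_n^{(0)}$ be the sum of the weight $0$ parts in \eqref{kunneth}.
The next lemma is a formal version of the generation theorem of \cite{KM}, with the dependence on $g$ made explicit.

\begin{lemma}\label{generation}
If a system $\calI$ contains $Y$, then $\calS_n=\calS_n^{(0)}+\calI_n$ for all $n$.
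\end{lemma}

\begin{proof}
We compute modulo $\calI$ and write $q_{12}=m_1(1,2)$.
By \eqref{edge}, with $Y$ as the first factor,
\begin{gather}\label{modY}
 m_i(1,2,S)\equiv q_{12}\,m_i(S)+\pi_{12}\,m_{i+1}(S).
\end{gather}
Take $i=0$ and $S=\{3,4\}$, and apply $c_{23}$.
By \eqref{loop} we obtain $(2g+2)q_{14}+k\pi_{14}\equiv0$.
Applying $c_{14}$ gives $(4g+2)k\equiv0$.
Hence $k\equiv0$ and $q\equiv0$.

Now apply $c_{23}$ to \eqref{modY} for any $S$ containing $3$.
This gives $(2g+1)m_{i+1}(S')\equiv0$ for all $i\ge0$ and all nonempty $S'$.
Then \eqref{modY} gives $m_0(S)\equiv0$ for $|S|\ge3$, and \eqref{loop} gives $m_i(\emptyset)\equiv0$ for $i\ge2$.
Expanding $\kappa_j=\int((2g-2)o+k)^{j+1}$, we obtain $\kappa_j\equiv0$ for $j\ge1$.
So all elements of positive weight lie in $\calI$.
\end{proof}

For a set $S$ of even size, let $\Pf(S)\in T_S$ be the sum of all matchings on $S$.
We write $\Pf$ for this class when $|S|=2g+2$.
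Let $\calK$ be the system generated by $\Pf$.
Let $\calJ\subset\calK$ be the system generated by $Y\cdot\Pf\in T_{2g+5}$, where the two factors are placed on disjoint sets of points.

\begin{lemma}\label{lower}
The system generated by $c_g(\bF_{2g-1}-\bE)$ contains $\calJ$.
The system $\calZ$ contains $\calK$.
\end{lemma}

\begin{proof}
The class $\Pi R_{2g+2}^{g+1}$ has weight $0$.
So only the partitions into pairs contribute to it, each pair through the term $1/2a$ of $\partial_su$.
Thus $\Pi R_{2g+2}^{g+1}=2^{-g-1}\Pf$.
The corresponding exponent of $a$ is $-2$, which proves the second statement.

Let $\calI$ be the system generated by $c_g(\bF_{2g-1}-\bE)$.
Let $0\le j\le3$, let $E$ be a set of $j$ points, and let $S$ be a disjoint set of $2g-1+j$ points.
Put
\begin{gather*}
 r_j(E;S)=\sum_{S'\subset S,\ |S'|=3-j}Y(E\cup S')\,\Pf(S\setminus S').
\end{gather*}
Each term contains $g-2+j$ factors $\pi$.

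The class $\Pi c_g(\bF_{2g-1}-\bE)$ has weight $1$, so neither the $\lambda_i$ nor the $\psi_i$ contribute to it.
By \eqref{cycle} it equals $2(-1)^gr_0$.
Hence $r_0\in\calI$.

For $j\le2$, a new point $e$, and $|S|=2g+j$, we claim that
\begin{align*}
 (g-1+j)\,r_{j+1}(E\cup e;S)={}&\sum_{\{b,c\}\subset S}\pi_{bc}\,r_j\bigl(E;(S\setminus\{b,c\})\cup e\bigr)\\
 &-(g-2+j)\sum_{b\in S}\pi_{eb}\,r_j(E;S\setminus b).
\end{align*}
Indeed, a term in which $e$ is a leg of $Y$ has $g-1+j$ pairs inside $S$, and it occurs that many times in the first sum.
A term containing $\pi_{eb}$ has $g-2+j$ pairs inside $S$.
It occurs that many times in the first sum and once in the second, so it cancels.

Applying the claim three times gives $r_3=Y\cdot\Pf\in\calI$.
\end{proof}

\subsection{Invariant theory of $\Sp(2g)$}

Let $\Sigma$ be a closed oriented surface of genus $g$, and let $V=H^1(\Sigma,\Q)$, regarded as an odd vector space.
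The inverse of the intersection form attaches an element of $(V^{\otimes n})^{\Sp(2g)}$ to each matching on $n$ points.
We use the two fundamental theorems of invariant theory \cite{DP}.
The first says that these elements span the invariants.
The second says that the linear relations among them are spanned by the products of $\Pf$ with a matching on the remaining points.
In particular there are no relations for $n\le2g+1$.

Let $\Lambda$ be a nonnegatively graded, graded-commutative $\Q$-algebra with $\Lambda^0=\Q$.
A \emph{formal curve} over $\Lambda$ is a graded-commutative $\Lambda$-algebra $H$ with a $\Lambda$-linear map $\int\colon H\to\Lambda$ of degree $-2$, such that:
\begin{itemize}
\item $H$ is free on elements $1$, $v_1,\dots,v_{2g}$ and $w$ of degrees $0$, $1$ and $2$, respectively, with $\int w=1$;
\item the pairing $(x,y)\mapsto\int xy$ is perfect.
\end{itemize}
For degree reasons $\int1=\int v_i=0$.
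Formal curves are stable under base change, and $H^*(\Sigma,\Q)$ is a formal curve over $\Q$.

Let $\Delta\in H\otimes_\Lambda H$ be the inverse of the pairing, let $-\psi\in H$ be its image under multiplication, and let $\kappa_j=\int\psi^{j+1}$.
Then $\int\psi=2g-2$, since $H$ has superdimension $2-2g$.
The standard identities of a Frobenius algebra give ring homomorphisms $\calS_n\to H^{\otimes n}$ that commute with pull-back and push-forward.
Their kernels form a system, which we call the \emph{kernel of $H$}.
It contains $\calK$ when $H=H^*(\Sigma,\Q)$.

\begin{lemma}\label{universal}
There is a formal curve whose kernel is $\calK$.
\end{lemma}

\begin{proof}
Let $\overline T_n=T_n/(T_n\cap\calK_n)$, graded by weight.
Permutations, multiplication by $\pi$ on two new points, and contractions make $n\mapsto\overline T_n$ a functor on the Brauer category with loop value $-2g$.
Products on disjoint sets of points make it lax symmetric monoidal.

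The tensor ideal generated by $\Pf$ acts by zero.
By the two fundamental theorems, the functor therefore descends to the category of the odd tensor powers $V^{\otimes n}$ and $\Sp(2g)$-equivariant maps.
It then extends to all algebraic representations, which form a semisimple category.
Let $V_\mu$ run over the irreducible ones, and put $\Lambda=\bigoplus_\mu\overline T(V_\mu)\otimes V_\mu^*$.
Then
\begin{gather*}
 \overline T_n\cong(\Lambda\otimes V^{\otimes n})^{\Sp(2g)},
\end{gather*}
and the lax monoidal structure makes $\Lambda$ an algebra.
The weight on $T_n$ has the parity of $n$, so $\Lambda$ is graded-commutative for the weight grading.
The weight $0$ part of $\overline T_n$ is $(V^{\otimes n})^{\Sp(2g)}$, so $\Lambda^0=\Q$.

Put $H=\Lambda\otimes(\Q1\oplus V\oplus\Q o)$.
Give it the perfect pairing for which $1$ and $o$ form a hyperbolic pair, orthogonal to $V$.
By \eqref{kunneth}, we obtain isomorphisms
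\begin{gather}\label{iso}
 \calS_n/\calK_n\cong(H^{\otimes n})^{\Sp(2g)}
\end{gather}
compatible with permutations, products on disjoint sets, and contractions.
So each class in $\calS_{m+n}$ defines a $\Lambda$-linear map $H^{\otimes m}\to H^{\otimes n}$, compatibly with the composition of correspondences.

Use $\Delta_{123}$ to define a product on $H$, and $1\in\calS_1$ to define $\int$.
The identities among diagonals show that the product is associative and graded-commutative with unit $1$, and that $\int xy$ is the given pairing.
Hence $H$ is a formal curve.
The product of $\calS_n$ is obtained by applying the correspondence $\Delta_{123}$ at each point, so \eqref{iso} is multiplicative.
It sends $\Delta_{12}$ to $\Delta$ and commutes with push-forward.
Thus it is the homomorphism attached to $H$, and the kernel of $H$ is $\calK$.
\end{proof}

\begin{lemma}\label{meet}
For $n\le2g+1$, we have $\calJ_n=\calK_n$.
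\end{lemma}

\begin{proof}
Let $\calI_m$ consist of those $x\in\calS_m$ whose product with a copy of $\Pf$ on new points lies in $\calJ$.
This is a system containing $Y$.

The ideal $\calK_n$ is spanned by the push-forwards of $\Pf\cdot M$ along the points of $\Pf$, with $M\in\calS_{2g+2+n}$.
By Lemma \ref{generation}, we may assume that $M\in\calI$ or $M\in\calS^{(0)}_{2g+2+n}$.
In the first case, the push-forward is a contraction of the product of $M$ with a copy of $\Pf$ on new points, so it lies in $\calJ_n$.
In the second case, it lies in $\calS_n^{(0)}$ and maps to zero in $H^*(\Sigma^n,\Q)$.
For $n\le2g+1$, the map $\calS_n^{(0)}\to H^*(\Sigma^n,\Q)$ is injective by the second fundamental theorem, so the push-forward is zero.
\end{proof}

\subsection{Relations on a formal curve}

We now show that both families of relations hold on every formal curve.
For Faber's relations, we need a substitute for the fact that a line bundle of degree at least $2g-1$ has no higher cohomology.

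Let $H$ be a formal curve over $\Lambda$, and let $\ell\in H^2$ be such that $n=\int\ell$ is an integer.
Define $\ch_j(\ell)\in\Lambda^{2j}$ and a Laurent series $Z_\ell$ in $t^{-1}$ by
\begin{gather*}
 \sum_j\ch_j(\ell)=\int\frac{\psi\exp\ell}{\exp\psi-1},\qquad
 Z_\ell(t)=t^{n+1-g}\exp\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\ch_j(\ell)\,t^{-j}.
\end{gather*}
This is the Chern polynomial predicted by Grothendieck--Riemann--Roch.
For $b\in\Lambda^2$ we have $Z_{\ell+b}(t)=Z_\ell(t+b)$.

After the base change from $\Lambda$ to $H$, the diagonal $\Delta$ is a class of degree $2$ with integral $1$.
We have $\exp\Delta-1=\Delta\,(1-\exp(-\psi))/\psi$, so $\ch(\ell+\Delta)-\ch(\ell)=\exp(\ell-\psi)$.
Therefore
\begin{gather}\label{addpoint}
 Z_{\ell+\Delta}(t)=(t+\ell-\psi)\,Z_\ell(t)\qquad\text{in }H((t^{-1})).
\end{gather}

\begin{lemma}\label{RR}
If $n\ge2g-1$, then $Z_\ell(t)$ is a polynomial in $t$.
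\end{lemma}

\begin{proof}
Each coefficient of $Z_\ell$ is homogeneous, so we may replace $\Lambda$ by $\Lambda/\Lambda^{>\delta}$ for an arbitrary $\delta$.
We prove the statement for all base changes of this formal curve simultaneously, by descending induction on $n$.

Over any base change, write $\ell=b+\sum_i\xi_iv_i+nw$, where $b$ has degree $2$ and the $\xi_i$ have degree $1$.
The coefficients of $Z_{\ell-b}$ lie in the subalgebra generated by $\Lambda$ and $\xi_1,\dots,\xi_{2g}$.
This subalgebra vanishes in degrees greater than $\delta+2g$.
Hence $Z_{\ell-b}$, and with it $Z_\ell$, is a polynomial as soon as $2(n+2-g)>\delta+2g$.

Suppose that the statement holds for $n+1$.
Applying $\int$ to \eqref{addpoint} shows that $(n+2-2g)Z_\ell$ is a polynomial.
The factor $n+2-2g$ is nonzero for $n\ge2g-1$.
\end{proof}

\begin{lemma}\label{Faberholds}
The kernel of every formal curve contains $\calF$.
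\end{lemma}

\begin{proof}
We make a base change to a tensor power of $H$ whose factors are indexed by points, and write $[i]$ for the diagonal class of the point $i$.
For a set $S$ of points, let $D_S=\sum_{i\in S}[i]$.
We have $Z_0=\sum_i\lambda_it^{1-g-i}$, and $c(\bE)^{-1}=\sum_i(-1)^i\lambda_i$.
So \eqref{addpoint} gives, for $|S|=2g-1$,
\begin{gather*}
 Z_{D_S}(t)=\sum_{j\ge0}(-1)^jc_j(\bF_S-\bE)\,t^{g-j}.
\end{gather*}
By Lemma \ref{RR}, the terms with $j>g$ vanish.

It remains to show that the constant term $c_S$ of $Z_{D_S}$ vanishes.
Let $D=D_{[2g]}$, and let $y$ be a further point.
Applying \eqref{addpoint} to $\ell=D-[y]$, we obtain
\begin{gather*}
 Z_D=\Bigl(t+\sum_{i=1}^{2g}\Delta_{iy}\Bigr)Z_{D-[y]}=t\,Z_{D-[y]}+\sum_{i=1}^{2g}\Delta_{iy}\,Z_{D-[i]} .
\end{gather*}
The series $Z_{D-[y]}$ is a polynomial by Lemma \ref{RR}.
Since $Z_D$ does not involve $y$, applying $\int_y$ and setting $t=0$ gives
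\begin{gather*}
 \sum_{i=1}^{2g}c_{[2g]\setminus\{i\}}=0 .
\end{gather*}
The tensor $c_S$ is symmetric, so it is an element of the free graded-commutative $\Lambda$-algebra on the module $H$.
The last equation says that its product with the generator $1\in H$ is zero.
This generator is an even polynomial variable, so $c_S=0$.
\end{proof}

\begin{lemma}\label{FZholds}
The kernel of every formal curve contains $\calZ$.
\end{lemma}

\begin{proof}
Take even variables $s_0=a^2$ and $s_2$, and odd variables $\xi_1,\dots,\xi_{2g}$.
Put
\begin{gather*}
 \mathbf s=s_0+\sum_i\xi_iv_i+s_2w,\qquad E=\exp\int W(\mathbf s,\hbar).
\end{gather*}
Here $W$ is expanded in powers of $\hbar=-\psi$ and $\mathbf s-s_0$.
We complete with respect to the degree in $\Lambda$, and allow power series in $s_2$.

The part of $\int W(\mathbf s,\hbar)$ of degree $0$ in $\Lambda$ is
\begin{gather*}
 as_2+\frac1{4a}\int\Bigl(\sum_i\xi_iv_i\Bigr)^2+(g-1)\log a .
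\end{gather*}
Its part of any positive degree is a polynomial in $a^{\pm1}$, $\xi_i$ and $s_2$.
There are only finitely many $\xi_i$.
Hence, in each degree of $\Lambda$, the series $E$ is $\exp(as_2)$ times a polynomial in $a^{\pm1}$, $\xi_i$ and $s_2$.
In particular, in each degree, the order of its pole at $a=0$ is bounded independently of the power of $s_2$.

Let $\nabla$ be the $H$-valued derivation in the variables $s_0,\xi_i,s_2$, with constant coefficients, that is determined by $\nabla\mathbf s=\Delta$.
For a power series $f$, we have $\nabla f(\mathbf s)=\Delta f'(\mathbf s)$ and $\nabla\int f(\mathbf s)=f'(\mathbf s)$.
Thus $\nabla E=u(\mathbf s,\hbar)E$.
By induction, $\nabla^{\otimes n}E$ at $\xi_i=s_2=0$ is the image of $G_n$ in $H^{\otimes n}$.

Let $E^+$ be the part of $E$ that is even in $a$.
It suffices to show that $E^+$ contains no negative power of $s_0$, because $\nabla$ preserves this property and commutes with taking the even part.

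Multiply the two factors of $H$ in $\nabla^{\otimes2}E$.
By \eqref{riccati}, we obtain $(\nabla\cdot\nabla)E=\mathbf sE$.
The same equation holds for $E^+$, and for the class of $E^+$ modulo the series without negative powers of $s_0$.
Suppose that this class is nonzero, and let $Q$ be its nonzero component of lowest degree in $\Lambda$.

Modulo $\Lambda^{>0}$, the operator $\nabla$ is the sum of $1\cdot\partial_{s_2}$, $w\,\partial_{s_0}$, and terms $v_i\partial_{\xi_j}$ with rational coefficients.
The components of the equation along $1$ and along $w$ therefore give
\begin{gather*}
 \partial_{s_2}^2Q=s_0Q,\qquad (2\partial_{s_0}\partial_{s_2}+L)Q=s_2Q,
\end{gather*}
where $L$ is an operator in the $\xi_i$ alone.
The pole order is bounded, so some power of $s_0$ annihilates $Q$.
By the first equation, $Q$ is then a polynomial in $s_2$.
The second equation is now impossible, since its right-hand side has higher degree in $s_2$ than its left-hand side.
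\end{proof}

\subsection{The equality of the two ideals}

We can now compare the two systems.

\begin{theorem}\label{main}
We have $\calF_n\subset\calZ_n$ for all $n$, with equality for $n\le2g+1$.
In particular,
\begin{gather*}
 I_g^{\Fab}=I_g^{\FZ}.
\end{gather*}
\end{theorem}

\begin{proof}
Apply Lemmas \ref{Faberholds} and \ref{FZholds} to the formal curve of Lemma \ref{universal}.
This gives $\calF\subset\calK$ and $\calZ\subset\calK$.
Together with Lemma \ref{lower}, we obtain
\begin{gather}\label{sandwich}
 \calJ\subset\calF\subset\calK=\calZ .
\end{gather}
By Lemma \ref{meet}, these inclusions are equalities for $n\le2g+1$.
For $n=0$, we have $\calF_0=I_g^{\Fab}$ by definition and $\calZ_0=I_g^{\FZ}$ by Lemma \ref{unpointed}.
\end{proof}

\begin{remark}
One may prefer to define Faber's classes using the truncated series $1-\lambda_1+\dots+(-1)^g\lambda_g$ in place of $c(\bE)^{-1}$.
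This does not change $\calF$.
Indeed, Lemma \ref{RR} applied to $\ell=\psi+\Delta$ shows that $\sum_i\lambda_it^{g-i}$ is a polynomial on every formal curve.
So $\lambda_i\in\calK_0=\calJ_0$ for $i>g$.
The class $c_g(\bF_{2g-1}-\bE)$ is the same in both conventions, and it generates a system containing $\calJ$.
\end{remark}

\section{Further consequences}

\subsection{A single generator}

Faber's method uses all the Chern classes $c_j$ with $j\ge g$.
The first of them is enough.

\begin{corollary}\label{single}
The system $\calF$ equals $\calJ$, and it is generated by $c_g(\bF_{2g-1}-\bE)$.
\end{corollary}

\begin{proof}
The generators of $\calF$ lie in $\calK_{2g-1}$ by \eqref{sandwich}, and $\calK_{2g-1}=\calJ_{2g-1}$ by Lemma \ref{meet}.
So $\calF\subset\calJ$.
By Lemma \ref{lower}, $\calJ$ is contained in the system generated by $c_g(\bF_{2g-1}-\bE)$, which is contained in $\calF$.
\end{proof}

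\subsection{Many marked points}

The range of $n$ in Theorem \ref{main} is optimal.

\begin{theorem}\label{sharp}
For $n\ge2g+2$, we have $\calF_n\ne\calZ_n$.
\end{theorem}

\begin{proof}
By Corollary \ref{single}, $\calF$ is contained in the system generated by $Y$.
Since $\Pi Y=Y$ and $\Pi$ is self-adjoint, an element of $T_m$ in that system is a sum of contractions of $Y$ with elements of $T_{m+3}$.
All its homogeneous components therefore have positive weight.

The class $\Pf$ has weight $0$.
It is nonzero, because it contains the basis monomial $\Delta_{12}\Delta_{34}\cdots\Delta_{2g+1,2g+2}$ with coefficient $1$.
Hence $\Pf\in\calZ_{2g+2}\setminus\calF_{2g+2}$.
For larger $n$, the pull-back of $\Pf$ lies in $\calZ_n$.
It does not lie in $\calF_n$, since multiplying it by $o$ at the extra points and pushing forward returns $\Pf$.
\end{proof}

\subsection{The missing relation in genus $24$}

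In genus $24$ there are $77$ kappa monomials of degree $12$, and the socle pairing has rank $36$ in this degree.
So the Gorenstein conjecture predicts $41$ independent relations.
By a known computer calculation, the Faber--Zagier relations give only $40$ (see \cite{PP,Pixton}).
Searches by Faber's method have not produced the remaining one.
Theorem \ref{main} shows that they cannot.

\begin{corollary}
For every $g$ and $d$, Faber's method gives all relations in $R^d(\M_g)$ if and only if the Faber--Zagier relations do.
In particular, by the calculation just quoted, $\Q[\kappa_1,\kappa_2,\dots]/I_{24}^{\Fab}$ has dimension $37$ in degree $12$.
\end{corollary}

\end{document}
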